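\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\parag}[1]{\vspace{2mm}

\noindent{\bf #1} }

\newcommand{\RR}{\ensuremath{\mathbb R}}
\newcommand{\FF}{\ensuremath{\mathbb F}}
\newcommand{\pts}{\mathcal P}
\newcommand{\qts}{\mathcal Q}
\newcommand{\flats}{\mathcal F}
\def\eps{{\varepsilon}}

\begin{document}

\title{Point-Hyperplane Incidences with No Four-Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the maximum number of incidences between $m$ points and $n$ hyperplanes in $\RR^d$ when no two points lie on two common hyperplanes.
The result holds for all $m$ and $n$ and in every dimension.
For $m=n$ the maximum is $\Theta(n^{3/2-1/(4d-2)})$, and the same expression solves the Zarankiewicz problem for $K_{2,2}$ in semi-algebraic graphs in $\RR^d$.
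The upper bound for hyperplanes was known, but for $d\ge 3$ the constructions that matched it only avoided larger complete bipartite graphs.

Our construction is explicit.
It places points and hyperplanes in an integer grid so that, modulo a prime, they behave like points and lines in a finite plane.
The construction extends to flats of every dimension, where it shows that the leading term of an incidence bound of Do and Sheffer is tight.
We also show that point-hyperplane incidence graphs in a large fixed dimension nearly attain the Tur\'an exponents of $K_{3,3}$, $C_6$, and $C_{10}$.
\end{abstract}

\section{Introduction}

Most incidence bounds combine a combinatorial restriction with a geometric argument.
The basic example is that of points and lines, where the restriction is that two points lie on at most one common line.
By itself, this restriction allows $n$ points and $n$ lines to have about $n^{3/2}$ incidences, as they do in a finite projective plane.
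The geometry of $\RR^2$ lowers the exponent to $4/3$.

In this paper we keep the same restriction and move to hyperplanes in $\RR^d$.
The usual partitioning arguments then lead to the exponents $4/3, 7/5, 10/7,\ldots$ for $d=2,3,4,\ldots$.
We show that every one of these exponents is optimal.

\parag{The incidence problem.}
Let $\pts$ be a set of points and let $\Gamma$ be a family of subsets of $\RR^d$.
The \emph{incidence graph} is the bipartite graph with parts $\pts$ and $\Gamma$ in which every point is joined to the sets that contain it.
We write $I(\pts,\Gamma)$ for its number of edges.
A copy of $K_{s,t}$ consists of $s$ points and $t$ sets that contain all of them.
In particular, a copy of $K_{2,2}$ is a four-cycle.
The constants in our asymptotic notation may depend on dimensions, on degree bounds, on the forbidden graph, and on $\eps$.
They never depend on $m$ or $n$.

Szemer\'edi and Trotter \cite{ST83} proved that $m$ points and $n$ lines in $\RR^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences, and this bound is tight.
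The following is the case $s=2$ of a general bound for graphs with no $K_{s,t}$.

\begin{theorem}[Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ17}] \label{th:FPSSZ}
Consider $m$ points and $n$ varieties of bounded degree in $\RR^d$, with no $K_{2,t}$ in the incidence graph.
Then for every $\eps>0$, the number of incidences is
\[ O\left(m^{\frac{2d-2}{2d-1}+\eps}n^{\frac{d}{2d-1}}+m+n\right). \]
\end{theorem}

For hypersurfaces, the $\eps$ was removed by Walsh \cite{Walsh20}.
Several works have studied whether Theorem \ref{th:FPSSZ} is tight.
Lower bounds in $\RR^3$ appear in Brass and Knauer \cite{BK03} and in Apfelbaum and Sharir \cite{AS07}.
For $d\ge 4$, Sheffer \cite{Sheffer16} matched the exponents up to $\eps$, with $t=(d-1)/\eps$ and for one specific relation between $m$ and $n$.
Do and Sheffer \cite{DS21} did so for all $m=O(n^d)$, with $t$ a sufficiently large constant depending on $d$.
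Thus, as noted by Milojevi\'c, Sudakov, and Tomon \cite{MST24}, in higher dimensions the bound was known to be tight only for sufficiently large $t$.

There is a geometric reason for this.
The standard way of avoiding $K_{2,t}$ is to take the normals of the hyperplanes in general position, so that no line is contained in $t$ hyperplanes.
Since any $d-1$ hyperplanes with independent normals have a common line, this approach requires $t\ge d$.
When $t=2$, two hyperplanes typically share an entire $(d-2)$-dimensional flat, and each of these flats may contain only one of the points.
For this case, we are not aware of any previous lower bound that is better than the planar one, in any fixed dimension.

\parag{Hyperplanes.}
Let $I_d(m,n)$ be the maximum number of incidences between $m$ points and $n$ hyperplanes in $\RR^d$ with no $K_{2,2}$ in the incidence graph.
Our main result gives the order of magnitude of this function.

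\begin{theorem} \label{th:Main}
For every $d\ge 2$ and all positive integers $m$ and $n$,
\[ I_d(m,n) = \begin{cases}
\Theta\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}+n\right), & \quad m\le n, \\[2mm]
\Theta\left(m^{\frac{d}{2d-1}}n^{\frac{2d-2}{2d-1}}+m\right), & \quad m\ge n.
\end{cases} \]
In particular, $I_d(n,n)=\Theta\left(n^{3/2-1/(4d-2)}\right)$.
\end{theorem}

The new part of Theorem \ref{th:Main} is the lower bound.
It shows that, when $m\le n$, the exponents of Theorem \ref{th:FPSSZ} are optimal for every $t\ge 2$.

As an example, $n$ points and $n$ planes in $\RR^3$ can have $\Theta(n^{7/5})$ incidences while every two planes share at most one of the points.
This may be compared with the theorem of Solymosi and Tao \cite{ST12}, which gives $O(n^{4/3+\eps})$ incidences for flats that pairwise share at most one point of the \emph{ambient space}.
The two hypotheses impose the same forbidden subgraph, yet they lead to different exponents.

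\parag{Semi-algebraic graphs.}
A set is \emph{semi-algebraic of total degree at most $D$} if membership in it is determined by the signs of finitely many real polynomials whose degrees add up to at most $D$.
A bipartite graph with parts $\pts,\qts\subset\RR^d$ is \emph{semi-algebraic of total degree at most $D$} if its edges are the pairs of $\pts\times\qts$ that belong to such a subset of $\RR^{2d}$.
Fox et al.\ \cite{FPSSZ17} studied the Zarankiewicz problem for these graphs, and singled out the tightness of their upper bounds as the main open question.
We obtain the exact order of magnitude when the forbidden graph is $K_{2,2}$.

\begin{theorem} \label{th:Semi}
Fix $d\ge 2$ and $D\ge 2$, and let $m\le n$.
Consider the bipartite semi-algebraic graphs in $\RR^d$ of total degree at most $D$, with parts of sizes $m$ and $n$ and with no $K_{2,2}$.
The maximum number of edges in such a graph is
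\[ \Theta\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}+n\right). \]
\end{theorem}

That is, up to a constant factor, a single bilinear equation does as well as any bounded system of polynomial equations and inequalities.

\parag{Flats of any dimension.}
Do and Sheffer \cite{DS21} extended Theorem \ref{th:FPSSZ} to $k$-dimensional varieties in $\RR^d$.
When there is no $K_{2,t}$, the leading term of their bound is, up to a factor of $m^\eps$,
\[ T_{k,d}(m,n) = m^{\frac{2k}{d+k}}n^{\frac{d}{d+k}}. \]
The other terms measure how strongly the objects cluster on varieties of bounded degree.
Do and Sheffer stated their belief that this leading term is tight, which is known for $k=1$, $k=d/2$, and $k=d-1$.

Finding $T_{k,d}(m,n)$ incidences is not enough to confirm this belief, since one can get at least that many by placing everything inside one $(k+1)$-dimensional flat.
One also has to control the clustering.
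We refer to a $k$-dimensional affine subspace as a \emph{$k$-flat}.
We say that a $k$-flat $F$ has an \emph{excess intersection} with a real variety $W\subseteq \RR^d$ if $F\cap W$ is non-empty and
\[ \dim(F\cap W) > \dim W - (d-k). \]

\begin{theorem} \label{th:Flats}
Let $1\le k<d$, and set
\[ h=d-k, \qquad \mu=\max\{k,h-1\}, \qquad \theta=\frac{h(2\mu+1)}{d+h\mu}. \]
Let $m$ and $n$ be positive integers with $m^\theta\le n\le m^2$, and write $T=T_{k,d}(m,n)$.
Then there exist a set $\pts$ of at most $m$ points and a set $\flats$ of at most $n$ $k$-flats in $\RR^d$ with the following properties. \\
(a) The incidence graph contains no $K_{2,2}$. \\
(b) $I(\pts,\flats)=\Omega(T)$. \\
(c) For every $D$, each real variety that is defined by polynomials of degree at most $D$ has an excess intersection with $O_{d,D}\left((T/m)^2\right)$ flats of $\flats$.
\end{theorem}

We always have $1\le\theta<2$, and $\theta=1$ for hyperplanes.
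For other values of $k$ we do not claim that this range of $n$ is the largest possible.
In Section \ref{ssec:Excess} we check that property (c) reduces the entire upper bound of \cite{DS21} to $O(m^\eps T)$.
Thus, in the above range, that bound is tight up to the factor $m^\eps$ for all $k$ and $d$, already when $t=2$.

\parag{Other forbidden subgraphs.}
As $d$ grows, the exponent in Theorem \ref{th:Main} approaches $3/2$, which is the exponent for arbitrary graphs with no $K_{2,2}$.
A variant of our construction shows that the same happens for other classical Tur\'an problems.

\begin{theorem} \label{th:Other}
Let $\eps>0$. \\
(a) For every $s\ge 2$ there exists $d$ such that, for all $n$, some $n$ points and $n$ hyperplanes in $\RR^d$ have $\Omega(n^{2-1/s-\eps})$ incidences and no $K_{s,(s-1)!+1}$ in their incidence graph. \\
(b) For $s\in\{3,5\}$ there exists $d$ such that, for all $n$, some $n$ points and $n$ hyperplanes in $\RR^d$ have $\Omega(n^{1+1/s-\eps})$ incidences and no cycle of length $2s$ in their incidence graph.
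\end{theorem}

Up to the $\eps$, these match the upper bounds for arbitrary graphs \cite{BS74,KST54}.
For $s=3$, part (a) gives $\Omega(n^{5/3-\eps})$ incidences with no $K_{3,3}$.
An exponent approaching $5/3$ was obtained in \cite{DS21} for graphs with no $K_{3,t}$, where $t$ depends on the dimension.
Our results do not determine the exponent for $K_{s,s}$ in a fixed dimension when $s\ge 3$.
For bounds on that problem, see \cite{AS07,BCV19,BK03,SuTo24}.

\parag{The idea behind the construction.}
Consider hyperplanes of the form $y=v\cdot x+z$, where $x,v\in\RR^{d-1}$.
If two points lie on two such hyperplanes, then $(x-x')\cdot(v-v')=0$.
In the plane this cannot happen for $x\neq x'$ and $v\neq v'$, because $\RR$ has no zero divisors.
In higher dimensions the dot product has many zero divisors.
We avoid them by choosing integer vectors whose dot product, reduced modulo a prime $p$, is just multiplication in $\FF_p$.
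The vector $x$ lists the digits of one residue, and the vector $v$ lists shifts of another.
Since digits are small, the dot products take few values, and this forces many incidences.

\parag{Related techniques in previous works.}
Our points form an unbalanced grid, as in Elekes' construction for the Szemer\'edi--Trotter theorem \cite{Elekes02}, which is the case $d=2$.
Certifying a property of lattice points by reducing them modulo a prime goes back to Erd\H os' no-three-in-line construction (see \cite{Roth51}).
B\'ar\'any, Harcos, Pach, and Tardos \cite{BHPT01} used this idea to find many short vectors in general position, and vectors of this kind serve as normals in \cite{BCV19,BK03,DS21,SuTo24}.
Our slope vectors are at the other extreme: modulo $p$, they all lie on one line.
They form a Korobov lattice \cite{Korobov60}.
The identity that pairs the digits of one residue with the shifts of another is also familiar from lattice cryptography (for example, see \cite{BGV12}).

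\section{Hyperplanes and flats} \label{sec:Flats}

This section contains our main construction and the proof of Theorem \ref{th:Flats}.
Hyperplanes are the special case $k=d-1$.
In Section \ref{ssec:Slopes} we describe the configuration and show that it has no four-cycles.
In Section \ref{ssec:Excess} we bound the number of excess intersections and choose the parameters.
For a positive integer $N$, we write $[N]=\{0,1,\ldots,N-1\}$.

\subsection{Slopes modulo a prime} \label{ssec:Slopes}

Let $k$ and $b$ be positive integers and let $p\ge b^k$ be a prime.
For $\tau\in[p]$, we define the \emph{slope}
\[ v(\tau) = \left(\tau,\ b\tau \bmod p,\ b^2\tau \bmod p,\ \ldots,\ b^{k-1}\tau \bmod p\right)\in [p]^k. \]
The $p$ slopes are distinct, since their first coordinates are.

\begin{lemma} \label{le:Slopes}
If $x,x'\in[b]^k$ are distinct and $\tau,\tau'\in[p]$ are distinct, then
\[ (x-x')\cdot\left(v(\tau)-v(\tau')\right)\neq 0. \]
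\end{lemma}
\begin{proof}
Set $\varphi(x)=x_1+bx_2+\cdots+b^{k-1}x_k$.
By the uniqueness of base-$b$ expansions, $\varphi$ is an injection from $[b]^k$ to $[b^k]\subseteq[p]$.
The definition of the slopes gives
\[ x\cdot v(\tau)\equiv \sum_{j=1}^k x_jb^{j-1}\tau = \varphi(x)\tau \pmod p. \]
Applying this four times, we get
\[ (x-x')\cdot\left(v(\tau)-v(\tau')\right) \equiv \left(\varphi(x)-\varphi(x')\right)(\tau-\tau') \pmod p. \]
Each factor on the right is a difference of two distinct elements of $[p]$, so neither is divisible by $p$.
Since $p$ is prime, the left side is not divisible by $p$, and in particular it is not zero.
\end{proof}

For example, when $k=b=2$ and $p=5$ the slopes are $(0,0)$, $(1,2)$, $(2,4)$, $(3,1)$, and $(4,3)$.
No difference of two of these is orthogonal to a side or to a diagonal of the unit square.

Now let $d>k$, and set $h=d-k$ and $L=kbp$.
We write a point of $\RR^d$ as $(x,y)$, where $x\in\RR^k$ and $y\in\RR^h$.
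For $\tau\in[p]^h$ and $z\in [L]^h$, consider the $k$-flat
\[ F(\tau,z)=\left\{(x,y)\in\RR^d \ :\ y_i=v(\tau_i)\cdot x+z_i \ \text{ for all } 1\le i\le h\right\}. \]
Our configuration is
\begin{equation} \label{eq:Config}
\pts=[b]^k\times[2L]^h \quad \text{ and } \quad \flats=\left\{F(\tau,z)\ :\ \tau\in[p]^h,\ z\in[L]^h\right\}.
\end{equation}

\begin{lemma} \label{le:Config}
The incidence graph of the configuration \eqref{eq:Config} contains no $K_{2,2}$.
Moreover,
\[ |\pts|=(2k)^hb^dp^h, \qquad |\flats|=k^hb^hp^{2h}, \qquad I(\pts,\flats)=k^hb^dp^{2h}. \]
\end{lemma}
\begin{proof}
We have $|\pts|=b^k(2L)^h$.
The flat $F(\tau,z)$ is the graph of an affine map from $\RR^k$ to $\RR^h$, and distinct pairs $(\tau,z)$ give distinct maps.
Thus, $|\flats|=p^hL^h$.

Every $x\in[b]^k$ satisfies $0\le v(\tau_i)\cdot x<L$, so $v(\tau_i)\cdot x+z_i\in[2L]$.
This implies that each flat of $\flats$ contains exactly one point of $\pts$ above each $x\in[b]^k$.
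We get that $I(\pts,\flats)=b^k|\flats|$.

Assume that two distinct points $(x,y),(x',y')\in\pts$ lie on both $F(\tau,z)$ and $F(\tau',z')$.
Since a graph of a map has only one point above $x$, we have $x\neq x'$.
For every $1\le i\le h$,
\[ (x-x')\cdot v(\tau_i) = y_i-y'_i = (x-x')\cdot v(\tau'_i). \]
By Lemma \ref{le:Slopes}, this implies $\tau_i=\tau'_i$.
We then have $z_i=y_i-v(\tau_i)\cdot x=z'_i$.
That is, the two flats are identical.
\end{proof}

\parag{Remark.}
Take $k=d-1$ and a prime $p$ between $b^{d-1}$ and $2b^{d-1}$.
Then Lemma \ref{le:Config} gives $\Theta(b^{2d-1})$ points, $\Theta(b^{2d-1})$ hyperplanes, and $\Theta(b^{3d-2})$ incidences.
This is the exponent $3/2-1/(4d-2)$ of Theorem \ref{th:Main}.

\subsection{Intersections with varieties} \label{ssec:Excess}

We rely on two standard properties of semi-algebraic sets (for example, see \cite[Chapters 2 and 4]{vdD98}).
Let $W\subseteq\RR^d$ be semi-algebraic, let $\pi:\RR^d\to\RR^h$ be linear, and for an integer $j\ge 0$ set
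\begin{equation} \label{eq:Fibers}
Z=\left\{z\in\RR^h\ :\ W\cap\pi^{-1}(z) \text{ is non-empty and has dimension at least } j\right\}.
\end{equation}
First, $Z$ is semi-algebraic, with total degree bounded in terms of $d$, $h$, and the total degree of $W$.
Indeed, a semi-algebraic set has dimension at least $j$ exactly when one of its coordinate projections to $\RR^j$ has a non-empty interior.
This is a first-order condition, so we may eliminate quantifiers while treating the coefficients that define $W$ and $\pi$ as parameters.
Second, $\dim Z+j\le \dim W$ whenever $Z$ is non-empty.

\begin{lemma} \label{le:Excess}
Let $\flats$ be as in \eqref{eq:Config}, and let $W\subseteq\RR^d$ be a variety that is defined by polynomials of degree at most $D$.
Then $W$ has an excess intersection with $O_{d,D}\left(b^{h-1}p^{2h-1}\right)$ flats of $\flats$.
\end{lemma}
\begin{proof}
We may assume that $W$ is not empty.
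By taking a sum of squares, $W$ is the zero set of one polynomial of degree at most $2D$.
Fix $\tau\in[p]^h$ and consider the linear map
\[ \pi(x,y)=\left(y_1-v(\tau_1)\cdot x,\ \ldots,\ y_h-v(\tau_h)\cdot x\right). \]
Note that $F(\tau,z)=\pi^{-1}(z)$.
Define $Z$ as in \eqref{eq:Fibers}, with $j=\max\{0,\dim W-h+1\}$.
Then $F(\tau,z)$ has an excess intersection with $W$ if and only if $z\in Z$.

The set $Z$ is either empty or of dimension at most $\dim W-j\le h-1$, so its interior is empty.
Let $g$ be the product of the non-zero polynomials in a description of $Z$ of total degree $O_{d,D}(1)$.
The signs of these polynomials are constant in a neighborhood of any point at which $g$ does not vanish.
Since $Z$ has no interior points, $g$ vanishes on $Z$.
By the Schwartz--Zippel lemma, $g$ has at most $L^{h-1}\deg g$ zeros in $[L]^h$.
Summing over the $p^h$ choices of $\tau$ and recalling that $L=kbp$ completes the proof.
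\end{proof}

It remains to express $b$ and $p$ in terms of $m$ and $n$.

\begin{proof}[Proof of Theorem \ref{th:Flats}]
Define positive reals $B$ and $R$ by
\[ B^{d+k}=\frac{m^2}{n} \quad \text{ and } \quad R^{h(d+k)}=\frac{n^d}{m^h}. \]
A direct calculation gives
\begin{equation} \label{eq:BR}
m=B^dR^h, \qquad n=B^hR^{2h}, \qquad T=B^dR^{2h}.
\end{equation}
The assumption $n\le m^2$ is equivalent to $B\ge 1$.
The assumption $n\ge m^\theta$ can be written as $n^d/m^h\ge (m^2/n)^{h\mu}$, so it is equivalent to $R\ge B^\mu$.

First assume that $R<4k$.
Then $1\le B\le R<4k$, so $T=O(1)$ and $T/m=R^h\ge 1$.
In this case, one point and one flat through it have all of the required properties.

We may thus assume that $R\ge 4k$.
By Bertrand's postulate, there is a prime $p$ with $R/(4k)<p\le R/(2k)$.
Set $b=\max\{1,\lfloor B/(4k)\rfloor\}$, and note that $B/(8k)\le b\le B$.
We claim that $b^\mu\le p$.
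This is clear when $b=1$, and otherwise
\[ b^\mu\le \frac{B^\mu}{4k}\le \frac{R}{4k}<p. \]
In particular $b^k\le p$, so we may take $\pts$ and $\flats$ to be the configuration \eqref{eq:Config}.

By Lemma \ref{le:Config}, property (a) holds.
Combining that lemma with \eqref{eq:BR} yields
\begin{align*}
|\pts| &= b^d(2kp)^h\le B^dR^h=m, \\[1mm]
|\flats| &= \left(kbp^2\right)^h\le B^hR^{2h}=n, \\[1mm]
I(\pts,\flats) &\ge b^dp^{2h}\ge (8k)^{-d}(4k)^{-2h}\,T.
\end{align*}
This proves (b).
Finally, $b^{h-1}\le b^\mu\le p$, so the bound of Lemma \ref{le:Excess} is $O_{d,D}(p^{2h})$.
Since $p^h\le R^h=T/m$, this proves (c).
\end{proof}

\parag{Comparing with the upper bound.}
We now check that Theorem \ref{th:Flats} matches \cite[Theorem 1.3]{DS21}.
Let $\mathcal R$ be the set of integer pairs $(k',d')$ with $1\le k'\le k$, $2\le d'\le d$, and $k/d<k'/d'<1$.
Assume that, for every $(k',d')\in\mathcal R$, each $d'$-dimensional variety of degree at most a suitable constant has a $k'$-dimensional intersection with at most $q$ of the flats.
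When there is no $K_{2,t}$, that theorem bounds the number of incidences by
\begin{equation} \label{eq:DS}
O\Bigg(\sum_{(k',d')\in\mathcal R\cup\{(k,d)\}} m^{\frac{2k'}{d'+k'}+\eps}\left(n^{\frac{d}{d-k}}\,q^{\frac{d'}{d'-k'}-\frac{d}{d-k}}\right)^{\frac{d'-k'}{d'+k'}}+m+n\Bigg).
\end{equation}
(The statement in \cite{DS21} allows a different $q$ for every pair. When these are equal, its products telescope to the above.)

A pair $(k',d')\in\mathcal R$ satisfies $d'-k'<k'(d-k)/k\le d-k$, so the intersections in question are excess intersections.
Set $r=T/m$.
By Theorem \ref{th:Flats}(c), for our configuration we may take $q=O(r^2)$.
Since $n^{d/(d-k)}=mr^{2d/(d-k)-1}$, the expression in the inner parentheses of \eqref{eq:DS} is
\[ O\left(mr^{\frac{2d'}{d'-k'}-1}\right)=O\left(mr^{\frac{d'+k'}{d'-k'}}\right). \]
Every term of the sum is therefore $O(m^{1+\eps}r)=O(m^\eps T)$.
By \eqref{eq:BR} we also have $m,n\le T$.
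We conclude that \eqref{eq:DS} is $O(m^\eps T)$, while the configuration has $\Omega(T)$ incidences.

\section{Semi-algebraic graphs} \label{sec:Semi}

This section contains the proofs of our three remaining theorems.
In Section \ref{ssec:Upper} we derive a matching upper bound, and then prove Theorems \ref{th:Main} and \ref{th:Semi}.
In Section \ref{ssec:Lift} we apply the digit expansion to other graphs over $\FF_p$, which leads to Theorem \ref{th:Other}.

\subsection{The matching upper bound} \label{ssec:Upper}

The upper bound follows from a standard partitioning argument.
We include it since we need a version with no $\eps$ that applies to all semi-algebraic sets.
We say that a set $\gamma$ \emph{crosses} a finite set $S$ if $\gamma$ contains some points of $S$ but not all of them.
The following is \cite[Theorem 1.3]{TY24}, applied to bipartite graphs whose second part is a single point, with error $1/r$.

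\begin{theorem}[Tidor and Yu \cite{TY24}] \label{th:TY}
For all $d$ and $D$ there is a constant $C\ge 1$ with the following property.
For every $r\ge 1$, every finite $\pts\subset\RR^d$ has a partition into at most $Cr^d$ parts such that, for each semi-algebraic set $\gamma\subseteq\RR^d$ of total degree at most $D$, the parts crossed by $\gamma$ contain at most $|\pts|/r$ points in total.
\end{theorem}

\begin{lemma} \label{le:Upper}
Let $d\ge 2$ and $m\le n$.
Let $\pts$ be a set of $m$ points in $\RR^d$, and let $\Gamma$ be a family of $n$ semi-algebraic subsets of $\RR^d$ (not necessarily distinct) of total degree at most $D$.
If the incidence graph contains no $K_{2,2}$, then
\[ I(\pts,\Gamma)=O\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}+n\right). \]
\end{lemma}
\begin{proof}
We begin with the combinatorial bound of \cite{KST54}.
Consider $S\subseteq\pts$ and a subfamily $\Gamma'$ of $\Gamma$, and write $a_\gamma=|S\cap\gamma|$.
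Since two points lie in at most one common set, we have $\sum_{\gamma\in\Gamma'} a_\gamma(a_\gamma-1)\le|S|^2$.
Applying the Cauchy--Schwarz inequality to the numbers $\max\{a_\gamma-1,0\}$ gives
\begin{equation} \label{eq:KST}
I(S,\Gamma')\le |S|\cdot|\Gamma'|^{1/2}+|\Gamma'|.
\end{equation}
In particular, at most $\sqrt n$ points form at most $2n$ incidences with $\Gamma$.

\parag{Handling half of the points.}
Assume that $\sqrt n<m\le n$.
We claim that there is a subset $\pts'\subseteq\pts$ with
\begin{equation} \label{eq:Half}
|\pts'|\ge m/2 \quad \text{ and } \quad I(\pts',\Gamma)=O\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}\right).
\end{equation}
Set $r=(m^2/n)^{1/(2d-1)}>1$ and $M=m/r^d$.
Since $m\le n$, we have $M=(n^d/m)^{1/(2d-1)}\ge n^{1/3}$.
Let $C$ be the constant from Theorem \ref{th:TY}.
If $M<4C$, then $m$ and $n$ are bounded and we may take $\pts'=\pts$.
We thus assume that $M\ge 4C$.

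We partition $\pts$ using Theorem \ref{th:TY}.
We say that a part is \emph{large} if it has at least $M/(2C)$ points, and let $\pts'$ be the union of the large parts.
The other parts contain at most $Cr^d\cdot M/(2C)=m/2$ points, so $|\pts'|\ge m/2$.

For a large part $S$, let $n_S$ be the number of sets of $\Gamma$ that cross $S$.
All of the following sums are over the large parts.
By Theorem \ref{th:TY}, we have $\sum_S|S|n_S\le mn/r$.
The definition of a large part and the Cauchy--Schwarz inequality then imply
\[ \sum_S n_S\le \frac{2C}{M}\cdot\frac{mn}{r}=2Cnr^{d-1} \quad \text{ and } \quad \sum_S|S|n_S^{1/2}\le m^{1/2}\left(\frac{mn}{r}\right)^{1/2}. \]
A large part has at least two points, so it is fully contained in at most one set of $\Gamma$.
By applying \eqref{eq:KST} to each large part and the sets that cross it, we obtain
\[ I(\pts',\Gamma)\le\sum_S\left(|S|+|S|n_S^{1/2}+n_S\right)\le m+m(n/r)^{1/2}+2Cnr^{d-1}. \]
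By our choice of $r$,
\[ m(n/r)^{1/2}=nr^{d-1}=m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}. \]
Since also $m\le nr^{d-1}$, this establishes \eqref{eq:Half}.

\parag{Iterating.}
We remove $\pts'$ and repeat the argument with the remaining points and the same family $\Gamma$, until at most $\sqrt n$ points are left.
After $i$ rounds there are at most $m/2^i$ points, so the bounds from \eqref{eq:Half} are dominated by a decreasing geometric series.
The points that are left at the end contribute at most $2n$ incidences.
\end{proof}

We can now complete the proof of our main result, which we restate for convenience.
\vspace{2mm}

\noindent {\bf Theorem \ref{th:Main}.}
\emph{For every $d\ge 2$ and all positive integers $m$ and $n$,}
\[ I_d(m,n) = \begin{cases}
\Theta\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}+n\right), & \quad m\le n, \\[2mm]
\Theta\left(m^{\frac{d}{2d-1}}n^{\frac{2d-2}{2d-1}}+m\right), & \quad m\ge n.
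\end{cases} \]
\begin{proof}
After a generic rotation, every hyperplane of a given configuration has the form $y=v\cdot x+z$, where $x,v\in\RR^{d-1}$.
The same equation states that the point $(v,z)$ lies on the hyperplane with slope $-x$ and intercept $y$.
This duality exchanges the two parts of the incidence graph, so $I_d(m,n)=I_d(n,m)$.
We may thus assume that $m\le n$.
The upper bound is then a special case of Lemma \ref{le:Upper}.

When $n>m^2$, the term $n$ dominates the asserted bound.
We obtain $n$ incidences by taking $n$ hyperplanes through one point and placing the other points off these hyperplanes.
When $m\le n\le m^2$, we apply Theorem \ref{th:Flats} with $k=d-1$, for which $\theta=1$.
This gives at most $m$ points and at most $n$ hyperplanes, with no $K_{2,2}$ and with
\[ \Omega\left(T_{d-1,d}(m,n)\right)=\Omega\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}\right) \]
incidences.
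In this range $T_{d-1,d}(m,n)\ge n$, so this is the asserted bound.
To have exactly $m$ points and $n$ hyperplanes, we add points and hyperplanes that participate in no incidences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Semi}]
Let the parts be $\pts$ and $\qts$, where $|\pts|=m$ and $|\qts|=n$.
Substituting a vertex of $\qts$ into the polynomials that define the edges gives a semi-algebraic subset of $\RR^d$ of total degree at most $D$.
Our graph is the incidence graph of $\pts$ and these $n$ sets, so the upper bound follows from Lemma \ref{le:Upper}.

For the lower bound, we take a configuration from Theorem \ref{th:Main} and rotate it so that every hyperplane has the form $y=v\cdot x+z$.
We represent such a hyperplane by the point $(v,z)\in\RR^d$.
The incidence graph is then defined by a single equation of degree two.
\end{proof}

\subsection{Lifting graphs from finite fields} \label{ssec:Lift}

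In Section \ref{ssec:Slopes} we used digits to imitate one multiplication in $\FF_p$.
We now use them to imitate an arbitrary system of polynomial equations.
Here we make no attempt to optimize the dimension.

\begin{lemma} \label{le:Lift}
For all positive integers $a,c,\Delta$ and every $\eps>0$, there exist $d$ and $\delta>0$ with the following property.
Let $p$ be a prime and let $f_1,\ldots,f_c$ be polynomials over $\FF_p$ in $2a$ variables, each of degree at most $\Delta$.
Let $G$ be the bipartite graph with parts $U,V\subseteq\FF_p^a$ whose edge set $E$ consists of the pairs $(u,v)$ with $f_1(u,v)=\cdots=f_c(u,v)=0$.
Then there are $|U|$ points and $|V|$ hyperplanes in $\RR^d$ whose incidence graph is isomorphic to a subgraph of $G$ and has at least $\delta p^{-\eps}|E|$ edges.
\end{lemma}
\begin{proof}
Let $w_1(u),\ldots,w_K(u)$ be the monomials of degree at most $\Delta$ in the coordinates of $u$, and write
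\[ f_i(u,v)=\sum_{j=1}^K w_j(u)g_{ij}(v). \]
Set $e=\lceil c/\eps\rceil$ and $b=\lceil p^{1/e}\rceil$.
We identify $\FF_p$ with $[p]$, so every element of $\FF_p$ can be written with $e$ digits in base $b$.

We define integer vectors $X(u)\in[b]^{Ke}$ and $Y_i(v)\in[p]^{Ke}$, with coordinates indexed by the pairs $(j,l)$ where $1\le j\le K$ and $l\in[e]$.
The coordinate $(j,l)$ of $X(u)$ is the coefficient of $b^l$ in the base-$b$ expansion of $w_j(u)$.
The coordinate $(j,l)$ of $Y_i(v)$ is $b^lg_{ij}(v) \bmod p$.
Setting $N=Kebp$, we get that
\[ X(u)\cdot Y_i(v)\in[N] \quad \text{ and } \quad X(u)\cdot Y_i(v)\equiv f_i(u,v) \pmod p. \]
Thus, $(u,v)\in E$ if and only if there exists $\lambda\in[Keb]^c$ such that
\begin{equation} \label{eq:Carry}
X(u)\cdot Y_i(v)=\lambda_ip \quad \text{ for all } 1\le i\le c.
\end{equation}
By the pigeonhole principle, there is a fixed $\lambda$ for which at least $|E|/(Keb)^c$ edges satisfy \eqref{eq:Carry}.
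Since $b\le 2p^{1/e}$, this is at least $(2Ke)^{-c}p^{-\eps}|E|$.

We next merge the $c$ equations into one.
Set $Y(v)=\sum_{i=1}^c N^{i-1}Y_i(v)$ and $\Lambda=\sum_{i=1}^c N^{i-1}\lambda_ip$.
Both sides of each equation in \eqref{eq:Carry} belong to $[N]$.
By the uniqueness of base-$N$ expansions, \eqref{eq:Carry} is equivalent to $X(u)\cdot Y(v)=\Lambda$.

Set $d=Ke+2$, and write a point of $\RR^d$ as $(\xi,\eta_1,\eta_2)$ with $\xi\in\RR^{Ke}$.
Let $\iota:V\to\RR$ be any injection.
We associate $u\in U$ with the point $(X(u),0,0)$, and $v\in V$ with the hyperplane
\[ Y(v)\cdot\xi+\eta_1+\iota(v)\eta_2=\Lambda. \]
The points are distinct, since the coordinates of $u$ are among the monomials $w_j(u)$.
The hyperplanes are distinct because of their last two coefficients.
A point lies on a hyperplane exactly when the corresponding pair satisfies \eqref{eq:Carry}, which completes the proof.
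\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Other}]
We may assume that $n$ is large.
In both parts we take a prime $p$ with $n^{1/s}/2<p\le n^{1/s}$, and apply Lemma \ref{le:Lift} to a known graph whose parts are subsets of $\FF_p^s$.

(a) Let both parts be $\FF_{p^{s-1}}\times\FF_p^*$, and join $(A,\alpha)$ to $(A',\alpha')$ when the norm of $A+A'$ over $\FF_p$ equals $\alpha\alpha'$.
In coordinates over $\FF_p$, this is one equation of degree at most $s$.
The graph has $p^{s-1}(p-1)(p^{s-1}-1)=\Omega(n^{2-1/s})$ edges.
Alon, R\'onyai, and Szab\'o \cite{ARS99} proved that any $s$ vertices of one part have at most $(s-1)!$ common neighbors.

(b) For $s\in\{3,5\}$, Wenger \cite{Wenger91} constructed a bipartite graph with no cycle of length $2s$, whose parts are copies of $\FF_p^s$ and whose edges are defined by $s-1$ quadratic equations.
This graph has $p^{s+1}=\Omega(n^{1+1/s})$ edges.

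In either case, Lemma \ref{le:Lift} provides at most $n$ points and at most $n$ hyperplanes, in a dimension that depends only on $s$ and $\eps$.
Their incidence graph is a subgraph of the original graph, so it avoids the same forbidden graph.
Since $p\le n$, it retains an $\Omega(n^{-\eps})$ fraction of the edges.
Adding points and hyperplanes with no incidences brings both sizes to exactly $n$.
\end{proof}

\end{document}
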